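\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\flow}{\operatorname{flow}}
\newcommand{\comp}{\operatorname{comp}}

\begin{document}

\title{Differential transcendence of the square-lattice Potts free energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether Onsager's solution of the Ising model has an analog for
the $q$-state Potts model on the square lattice in zero field.
As a function of the horizontal and vertical couplings, we show that the
free energy satisfies no algebraic differential equation unless $q=1$ or
$q=2$.
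This remains true when one coupling is fixed at any positive value.
In particular, the three-state and four-state models have no solution of
Onsager's kind.
The same conclusions hold for the mean number of clusters in anisotropic
bond percolation.

As a function of temperature, we show that the free energy satisfies no
algebraic differential equation when $q\neq1,2$ and the ratio of the
couplings is irrational.
For rational ratios, including the isotropic model, we prove this for
transcendental $q$ and show that equations of bounded size exist for only
finitely many $q$.
\end{abstract}

\section{Introduction}

The Potts model~\cite{potts52} is one of the basic models of a phase
transition.
Each vertex of a graph takes one of $q$ states, and adjacent vertices
prefer to agree.
When $q=2$ this is the Ising model, whose free energy on the square
lattice was computed by Onsager~\cite{onsager44} for all values of the
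horizontal and vertical couplings.
For $q\geq3$, Baxter~\cite{baxter73} computed the free energy at the
transition, but a formula for general couplings has been missing since
the model was introduced in 1952; see the accounts by Wu~\cite{wu82} and
Baxter~\cite{baxter82}.
This paper proves that, in a broad and precise sense, there is no such
formula.

We use the formulation of Fortuin and Kasteleyn~\cite{fk72}, which allows
any real $q>0$.
Each edge $e$ of a finite graph $(V,E)$ has a {\em coupling} $K_e>0$, and
the {\em partition function} is
\[
Z=\sum_{A\subseteq E}q^{\comp(A)}\prod_{e\in A}\bigl(\exp(K_e)-1\bigr),
\]
where $\comp(A)$ is the number of components of $(V,A)$.
On the square lattice, horizontal edges have coupling $K_1$ and vertical
edges have coupling $K_2$.
The {\em free energy} $f_q(K_1,K_2)$ is the limit of $|V|^{-1}\log Z$ over
large square grids.
Changing the temperature multiplies both couplings by the same factor.
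The model is {\em isotropic} if $K_1=K_2$.

To rule out a formula, we need a property that formulas have.
A function or formal power series $g(t)$ is {\em differentially algebraic}
if $P(t,g,g',\ldots,g^{(r)})=0$ for some nonzero complex polynomial $P$.
Otherwise it is {\em differentially transcendental}.
The differentially algebraic functions include the elementary,
hypergeometric, elliptic, and Painlev\'e functions.
They are closed under arithmetic, solving polynomial equations,
differentiation, indefinite integration, composition, and inversion.
For a function of two variables, an {\em algebraic partial differential
equation} is a nonzero polynomial relation among the variables, the
function, and finitely many of its partial derivatives.
The free energy $f_1=K_1+K_2$ is trivial, and Onsager's $f_2$ is
differentially algebraic in each coupling.

Our statements concern the regions where the high-temperature and
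low-temperature expansions converge, which any general formula must cover.
They pass to every analytic continuation of these expansions.

\paragraph*{Results}
We prove the following for every $q>0$ other than $1$ and $2$:
\begin{itemize}

\item
The function $f_q(K_1,K_2)$ satisfies no algebraic partial differential
equation, at either high or low temperature (Theorem~\ref{pde-theorem}).

\item
For {\em every} fixed $K_1>0$, the function $K_2\mapsto f_q(K_1,K_2)$ is
differentially transcendental, both for small $K_2$ and for large $K_2$
(Theorem~\ref{fixed-theorem}).

\item
For every irrational $\alpha>0$, the function
$\beta\mapsto f_q(\beta,\alpha\beta)$ is differentially transcendental for
large $\beta$ (Theorem~\ref{irrational-theorem}).

\item
For rational $\alpha>0$, the same holds if $q$ is transcendental.
Moreover, for each such $\alpha$, only finitely many $q$ admit an equation
of any given order and degree (Theorem~\ref{rational-theorem}).

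\end{itemize}
The first two results also hold for the mean number of clusters per site
in bond percolation, as a function of the two edge probabilities.
We do not settle the restriction of $f_q$ to the isotropic line for an
individual algebraic value such as $q=3$.

Section~\ref{related-section} compares these results with earlier ones.
Section~\ref{series-section} expands the free energy in one coupling and
finds poles of the coefficients at roots of unity.
Section~\ref{impossibility-section} uses the poles to prove the first two
results, and Section~\ref{temperature-section} proves the other two.
Section~\ref{future-section} lists some remaining questions.

\section{Related work} \label{related-section}

The closest earlier results concern the Ising model in three dimensions.
Tu~\cite{tu26} shows that the coefficients of its anisotropic
high-temperature series have poles at roots of unity of unbounded order,
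and deduces that the series is not D-finite.
Tu also excludes linear equations along temperature paths for all but
countably many coupling ratios.
Li, Li, Qi, and Sun~\cite{li26} use these poles to exclude algebraic
partial differential equations.
They also exclude ordinary ones when the longitudinal variable is fixed at
a transcendental value.
Once our poles have been found, the proof of Theorem~\ref{pde-theorem} is
their argument.
The poles in those papers come from branching trees in the transverse
plane, which have no counterpart in two dimensions, so the Potts model
needs a different calculation.
Ours gives the residues as explicit products.
This lets us fix a coupling at any value, with no exceptional set.

Luo and Tian~\cite{luo26a,luo26b} prove that the free energy of the
square-lattice Ising model is differentially transcendental in every
nonzero magnetic field.
They use the quadratic growth of the area of square droplets, and they
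handle algebraic parameters by passing to a $p$-adic absolute value or a
Galois conjugate.
Theorem~\ref{fixed-theorem} also uses all the absolute values of a number
field, but applies them to poles.
Theorem~\ref{rational-theorem} adapts the droplet argument of these papers
and of~\cite{li26}, with $q$ playing the role of the field.

Expansions that keep one coupling exact were applied to the Potts model by
Jaekel and Maillard~\cite{jaekel82} in their study of its inversion
relation.
Guttmann and Enting~\cite{guttmann96} proposed the accumulation of poles
in such expansions as a numerical test of unsolvability, and
Guttmann~\cite{guttmann00} surveys the evidence for a range of models.
The difficulty in making the test rigorous is to show that the poles do
not cancel.
Rechnitzer~\cite{rechnitzer06} did this for self-avoiding polygons.

Other results about the Potts model point in both directions.
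Vertigan~\cite{vertigan05} shows that evaluating the Tutte polynomial of a
planar graph is \#P-hard except when $q\in\{1,2\}$ and at finitely many
other points.
That result is about arbitrary finite graphs and does not constrain a
single infinite lattice.
On the other hand, Bernardi and Bousquet-M\'elou~\cite{bernardi17} show
that the Potts generating function summed over planar maps is
differentially algebraic for all $q$.
Our results show that this fails on the square lattice.

We also use several classical tools.
These are the finite lattice method of de Neef and Enting~\cite{deneef77},
Temperley's method of adding one row at a time~\cite{temperley56}, and
Hurwitz's recurrence for series solutions of differential
equations~\cite{hurwitz89}, which he used to restrict the primes in their
denominators.
The estimate that ends the proof of Theorem~\ref{fixed-theorem} is of the
kind used to find primitive divisors~\cite{schinzel74}.

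\section{Series expansion for the free energy} \label{series-section}

We begin by writing the free energy in terms of a power series $H_q(x,y)$
that is defined for every complex $q$.
We then determine where its coefficients first acquire each pole.

\subsection{Cluster expansion}

Let $c(A)=|A|-|V|+\comp(A)$ be the cycle rank of an edge set $A$.
Its {\em flow polynomial} is
\[
\flow(A)=\sum_{A'\subseteq A}(-1)^{|A\setminus A'|}q^{c(A')}.
\]
We need the following standard facts~\cite{tutte54}.
The flow polynomial is multiplicative over components and is unchanged by
suppressing a vertex of degree two.
It is zero if $A$ has a bridge and otherwise is monic of degree $c(A)$.
It vanishes at $q=1$ if $A$ is nonempty.
If $A$ is a plane graph and $q$ is a positive integer, it counts the
colorings of the faces of $A$ by $0,\ldots,q-1$ in which the outer face
has color $0$ and the two sides of every edge differ.

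Put $x_e=(\exp(K_e)-1)/(\exp(K_e)+q-1)$.
Then $Z=q^{|V|}\,\Phi\prod_e(1-x_e)^{-1}$, where
\begin{equation}
\Phi=\sum_{A\subseteq E}q^{c(A)}\prod_{e\in A}x_e\prod_{e\notin A}(1-x_e)
=\sum_{A\subseteq E}\flow(A)\prod_{e\in A}x_e. \label{phi-eqn}
\end{equation}
Let $\Phi_{m,L}\in\Z[q,x,y]$ be this polynomial for the grid with $m$ rows
and $L$ columns of unit squares, where $x_e=x$ on horizontal edges and
$x_e=y$ on vertical edges.
For integer $q\geq2$ it has a {\em coloring description}.
It is the sum over all colorings of the $mL$ squares by $0,\ldots,q-1$,
with the outside colored $0$, where each edge separating different colors
contributes its factor $x$ or $y$.

A {\em polymer} is a finite connected bridgeless subgraph of $\Z^2$ with at
least one edge.
A polymer $\gamma$ with $i$ horizontal and $j$ vertical edges has weight
$\flow(\gamma)x^iy^j$.
By Equation~(\ref{phi-eqn}), $\Phi_{m,L}$ is the sum over sets of
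vertex-disjoint polymers in the grid of the product of their weights.
The Mayer expansion (see~\cite[Ch.~5]{friedli17}) writes $\log\Phi_{m,L}$
as a sum over {\em clusters}, which are finite multisets of polymers with
connected union.
The weight of a cluster is the product of its polymers' weights times a
rational number.
This number is invariant under translation, does not depend on the grid,
and equals $1$ for a single polymer.

Let $w_{m,L}$ be the total weight of the clusters whose bounding box is a
given rectangle with $m$ rows and $L$ columns.
Counting translates gives
\begin{equation}
\log\Phi_{m,L}=\sum_{m'=1}^m\sum_{L'=1}^L(m-m'+1)(L-L'+1)\,w_{m',L'}.
\label{box-eqn}
\end{equation}
Every cluster weight is divisible by $q-1$, so we can define series in
$\Q[q][[x,y]]$ by
\[
W_m=\frac1{q-1}\sum_{L\geq1}w_{m,L},\qquad
H_q(x,y)=\sum_{m\geq1}W_m=\sum_{n\geq0}R_n(q,x)\,y^n.
\]
The union of a cluster is connected and bridgeless, so it has at least two
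vertical edges in each row of its bounding box.
Thus $W_m$ is divisible by $y^{2m}$.

Our first lemma shows that only one of the two variables needs to be
small.

\begin{lemma} \label{convergence-lemma}
For all $q_0\geq1$ and $0<r<1$ there is an $\eta>0$ such that $H_q(x,y)$ is
holomorphic for $|q|<q_0$, $|x|<r$, $|y|<\eta$.
In this region $L^{-2}\log\Phi_{L,L}$ converges uniformly to
$(q-1)H_q(x,y)$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ with $\rho=re^\delta<1$.
We use the criterion of Koteck\'y and Preiss~\cite{kp86}: if
$\sum_{\gamma\ni p}|\text{weight}(\gamma)|\,e^{\delta|V(\gamma)|}\leq\delta$
for each vertex $p$, then the weights of the clusters containing a given
vertex are absolutely summable.

Consider a polymer through $p$ with $i$ horizontal and $j$ vertical edges.
Mark $p$ and the ends of the vertical edges, giving at most $2j+1$ marked
vertices.
Each unmarked vertex has exactly two edges, both horizontal.
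Suppressing these vertices leaves at most $3j+1$ edges, so
$|\flow(\gamma)|\leq(2q_0)^{3j+1}$.
The polymer can be recovered from a breadth-first search of the marked
vertices that starts at $p$.
At each one we record which vertical edges are present and the lengths,
possibly zero, of the horizontal segments leading to the next marked
vertex on either side.
Each segment is recorded twice, so for fixed $j$ the sum of $\rho^i$ over
polymers is at most $\sum_{s\leq2j+1}\bigl(4/(1-\sqrt\rho)^2\bigr)^s$.
Since $|V(\gamma)|\leq i+j$, the sum in the criterion is at most
$\sum_{j\geq2}(C\eta)^j$ with $C=C(q_0,r,\delta)$.
This is at most $\delta$ for small $\eta$.

Our bounds on the weights are the same throughout the region, so the
cluster series for $(q-1)H_q$ converges absolutely and uniformly.
Its sum is holomorphic and vanishes at $q=1$.
The limit follows from Equation~(\ref{box-eqn}) by dominated convergence.
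\end{proof}

For bounded $K_1$ and small $K_2$, Lemma~\ref{convergence-lemma} gives
\begin{equation}
f_q=\log\frac{q}{(1-x)(1-y)}+(q-1)H_q(x,y),\qquad
x=\frac{e^{K_1}-1}{e^{K_1}+q-1},\quad y=\frac{e^{K_2}-1}{e^{K_2}+q-1}.
\label{high-eqn}
\end{equation}
The same series describes low temperature.
Take $x=e^{-K_1}$ and $y=e^{-K_2}$.
By the coloring description, $q\,\Phi_{L,L}\prod_ex_e^{-1}$ is the Potts
partition function of the dual graph for integer $q\geq 2$, and hence for
all $q$ since both are polynomials.
After a quarter turn, the dual graph is a grid with couplings $K_1$ and
$K_2$, plus one vertex and $4L$ edges that change $\log Z$ by $O(L)$.
Therefore, for $K_1$ bounded away from $0$ and large $K_2$,
\begin{equation}
f_q=K_1+K_2+(q-1)H_q(e^{-K_1},e^{-K_2}). \label{low-eqn}
\end{equation}
The added terms and changes of variable in Equations~(\ref{high-eqn})
and~(\ref{low-eqn}) are elementary.
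They do not affect the existence of an algebraic differential equation,
ordinary or partial, because differentially algebraic field extensions are
transitive~\cite[Ch.~II]{kolchin73}.
So for $q\neq1$ it suffices to study $H_q$.

The series $H_1$ has a meaning as well.
Equation~(\ref{phi-eqn}) says that $\Phi$ is the expectation of $q^{c(A)}$
when each edge $e$ is in $A$ independently with probability $x_e$.
Differentiating at $q=1$ shows that the mean number of components per site
in bond percolation is $1-x-y+H_1(x,y)$ in the region of
Lemma~\ref{convergence-lemma}.

\subsection{Finding the poles}

To keep track of denominators, we use the rings
\[
\cB_k=\Z\Bigl[q,x,\frac1x,\frac1{1-x},\ldots,\frac1{1-x^k}\Bigr],\qquad
\cA_k=\Q\otimes\cB_k,
\]
viewed as rings of Laurent series in $x$ over $\Q[q]$.
We first bound the denominators that $m$ rows can produce.

\begin{lemma} \label{strip-lemma}
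For all $m\geq1$ and $n\geq0$, we have $[y^n]W_m\in\cA_{m+1}$.
\end{lemma}

\begin{proof}
By Equation~(\ref{box-eqn}), the coefficientwise limit
\[
F_m=\lim_{L\to\infty}\log\frac{\Phi_{m,L+1}}{\Phi_{m,L}}
=(q-1)\sum_{m'=1}^m(m-m'+1)W_{m'}
\]
exists.
Since $(q-1)W_m=F_m-2F_{m-1}+F_{m-2}$ with $F_0=F_{-1}=0$, it suffices to
show that $[y^n]F_m\in\cA_{m+1}$.
The cycle rank of a polymer is at most its number of vertical edges, so
$[y^n]F_m$ has degree at most $n$ in $q$.
By Lagrange interpolation, we may therefore fix an integer $q\geq2$.

For a column of colors $\tau\in\{0,\ldots,q-1\}^m$, let $N(\tau)$ be the
number of changes in the sequence $0,\tau_1,\ldots,\tau_m,0$.
Thus $N(0)=0$, and $2\leq N(\tau)\leq m+1$ otherwise.
Define a matrix by
$M_{\sigma\tau}=y^{\#\{j:\sigma_j\neq\tau_j\}}x^{N(\tau)}$.
The coloring description gives $\Phi_{m,L}=(M^{L+1})_{00}$.

Let $\chi(X)$ be the characteristic polynomial of $M$ and let
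$\mathcal O=\Z[x,(1-x)^{-1},\ldots,(1-x^{m+1})^{-1}]$.
At $y=0$ the matrix is diagonal, $\chi(1)=0$, and
$\chi'(1)=\prod_{\tau\neq0}(1-x^{N(\tau)})$ is a unit of $\mathcal O$.
By Hensel's lemma, $\chi(X)=(X-\lambda)\chi_1(X)$ for some
$\lambda\in1+y\mathcal O[[y]]$.
Modulo the ideal $(x,y)$ of $\Z[[x,y]]$, the monic polynomial $\chi_1$ is a
power of $X$.
By the Cayley--Hamilton theorem, the sequence
$\Phi_{m,L+1}-\lambda\Phi_{m,L}$ obeys the linear recurrence in $L$ with
characteristic polynomial $\chi_1$.
It therefore tends to zero $(x,y)$-adically.
Each $\Phi_{m,L}$ has constant term $1$, so $F_m=\log\lambda$, whose
coefficients lie in $\Q\otimes\mathcal O$.
\end{proof}

Since $y^{2m}$ divides $W_m$, the denominator $1-x^{m+1}$ cannot be needed
before $R_{2m}$, and there it can come only from the first coefficient of
$W_m$.
That coefficient has a simple description.
Define
\[
\psi(s)=x^{-2s}+(q-2)x^{-s}-(q-1),
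\]
and note that $\psi(0)=0$.

\begin{lemma} \label{interval-lemma}
For all $m\geq1$,
\[
[y^{2m}]W_m=\sum_{I_1,\ldots,I_m}\ \prod_{j=1}^mx^{2|I_j|}
\prod_{j=1}^{m-1}\psi(|I_j\cap I_{j+1}|),
\]
where the sum is over sequences of nonempty finite intervals of integers,
up to simultaneous translation.
\end{lemma}

\begin{proof}
In a nonzero term, consecutive intervals meet and the order in $x$ is at
least $2\max_j|I_j|$.
So the sum is defined in $\Q[q][[x]]$, and it suffices to prove the
identity for integer $q\geq2$.

Give the vertical edges of row $j$ their own variable $y_j$.
We compute the coefficient of $y_1^2\cdots y_m^2$ in $\log\Phi_{m,L}$ in two
ways.
A cluster contributes to it exactly when it spans all $m$ rows and has
total degree $2m$ in the $y_j$.
Thus the coefficient is
\begin{equation}
\sum_{L'=1}^L(L-L'+1)[y^{2m}]w_{m,L'}. \label{firstway-eqn}
\end{equation}

For the second way, work modulo $y_1^3,\ldots,y_m^3$ and put $z_j=y_j^2$,
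so that $z_j^2=0$.
A row of a coloring now contributes only if it is entirely $0$, or is $0$
except on an interval $I_j\subseteq[1,L]$ where it has a single nonzero
color.
If $S$ is the set of rows of the second kind, the coloring has weight
\[
\prod_{j\in S}z_jx^{2|I_j|}\prod_{j:\ j,j+1\in S}(1+\phi_j).
\]
Here $\phi_j=x^{-2|I_j\cap I_{j+1}|}-1$ if the two intervals have the same
color, and $\phi_j=x^{-|I_j\cap I_{j+1}|}-1$ otherwise.

Expand the second product, and link rows $j$ and $j+1$ whenever $\phi_j$ is
chosen.
This splits $S$ into blocks of consecutive rows, and the sum over
intervals and colors factors over the blocks.
For a block $b$, let $\Omega_b$ be the sum of
$\prod_{j\in b}x^{2|I_j|}\prod_{j,j+1\in b}\phi_j$ over its intervals and
colors, and let $z^b=\prod_{j\in b}z_j$.
Then $\Phi_{m,L}$ is the sum of $\prod_b\Omega_bz^b$ over all families of
disjoint blocks, with adjacent blocks allowed.
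Because $z^bz^{b'}=0$ whenever $b$ and $b'$ meet, this sum equals
$\exp(\sum_b\Omega_bz^b)$.
Hence (\ref{firstway-eqn}) equals $\Omega_{[1,m]}$.

The first interval has $q-1$ possible colors.
Each later interval has one color equal to its predecessor's and $q-2$
others.
Summing over colors therefore replaces $\prod_j\phi_j$ by
$(q-1)\prod_j\psi(|I_j\cap I_{j+1}|)$.
Finally, subtract the identity for $L-1$ from the identity for $L$.
This leaves the sequences in $[1,L]$ whose rightmost point is $L$, and
letting $L\to\infty$ proves the lemma.
\end{proof}

Next we extract the part of this sum that involves $1-x^{m+1}$.
Let
\begin{equation}
\Gamma_m=(q-2)^{m-1}\prod_{j=1}^{m-1}
\left(\frac{x^j(1-x)}{(1-x^j)(1-x^{j+1})}\right)^2. \label{gamma-eqn}
\end{equation}
Thus $\Gamma_m$ is $(q-2)^{m-1}$ times a unit of $\cB_m$.

\begin{lemma} \label{residue-lemma}
For all $m\geq1$, we have
$[y^{2m}]W_m-\Gamma_m/(1-x^{m+1})\in\cA_m$.
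\end{lemma}

\begin{proof}
Let $u_m(l)$ be the part of the sum in Lemma~\ref{interval-lemma} with
$I_m=[1,l]$.
Then
\[
u_1(l)=x^{2l},\qquad
u_{m+1}(l)=x^{2l}\sum_Iu_m(|I|)\,\psi(|I\cap[1,l]|),
\]
where $I$ ranges over intervals.
We claim that there are polynomials $p_{m,a}$ with coefficients in $\cA_m$
such that, for all $l\geq1$,
\begin{equation}
u_m(l)=\Gamma_mx^{(m+1)l}+\sum_{a=2}^mp_{m,a}(l)\,x^{al}. \label{claim-eqn}
\end{equation}
The lemma follows by summing over $l$, because $\sum_{l\geq1}l^sx^{al}$ lies
in $\cA_m$ for $2\leq a\leq m$ and the first term sums to
$\Gamma_m/(1-x^{m+1})-\Gamma_m$.

The claim is clear for $m=1$.
For the inductive step we use the series
\[
T(z,t)=\sum_{l\geq1}(x^2t)^l\sum_Iz^{|I|}\psi(|I\cap[1,l]|)
\ \in\ \Z[q,x][[z,t]].
\]
A pair of overlapping intervals is determined up to translation by the
length $s$ of the overlap and by what happens on each side of it.
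On each side, either the intervals end together or exactly one of them
continues.
Each side therefore contributes the factor
$1+\frac z{1-z}+\frac{x^2t}{1-x^2t}$, and the overlap contributes
$\sum_{s\geq1}(x^2zt)^s\psi(s)$.
This gives
\begin{equation}
T(z,t)=\left(\frac{1-x^2zt}{(1-z)(1-x^2t)}\right)^2
\left(\frac{zt}{1-zt}+\frac{(q-2)xzt}{1-xzt}
-\frac{(q-1)x^2zt}{1-x^2zt}\right). \label{kernel-eqn}
\end{equation}
The factor $1-x^2zt$ cancels from the denominator, leaving only $1-z$,
$1-x^2t$, $1-zt$, and $1-xzt$.
Also, $T$ and its derivatives in $z$ have no pole at $t=\infty$.

Assuming Equation~(\ref{claim-eqn}) for $m$, the recurrence gives
\[
\sum_{l\geq1}u_{m+1}(l)\,t^l=\Gamma_mT(x^{m+1},t)
+\sum_{a=2}^m\bigl(p_{m,a}(z\partial_z)T\bigr)(x^a,t).
\]
This is a rational function of $t$ over $\cA_{m+1}$ with no pole at
infinity.
Its denominator is a product of factors $1-x^at$ with $2\leq a\leq m+2$.
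The elements $x^a$ in this range and their pairwise differences are units
of $\cA_{m+1}$.
So the function has a partial fraction expansion over $\cA_{m+1}$,
consisting of a constant and multiples of terms $(1-x^at)^{-s}$.
The coefficient of $t^l$ in such a term is $\binom{l+s-1}{s-1}x^{al}$.

The factor $1-x^{m+2}t$ occurs only in $\Gamma_mT(x^{m+1},t)$.
There it occurs once, in the middle term of Equation~(\ref{kernel-eqn}).
Evaluating at $t=x^{-m-2}$ shows that its partial fraction coefficient is
\[
\Gamma_m\,(q-2)\left(\frac{1-x}{(1-x^{m+1})(1-x^{-m})}\right)^2=\Gamma_{m+1}.
\]
This proves Equation~(\ref{claim-eqn}) for $m+1$.
\end{proof}

Combining the lemmas gives the first occurrence of each pole.
We state the result over $\Z$ because we will later reduce it modulo
primes.

\begin{theorem} \label{pole-theorem}
Let $k\geq2$.
If $n<2k-2$, then $nR_n\in\cB_{k-1}$.
If $n=2k-2$, then
\[
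nR_n-\frac{n\,\Gamma_{k-1}}{1-x^k}\in\cB_{k-1}.
\]
In particular, for every complex $q\neq2$ and every primitive $k$th root of
unity $\zeta$, the function $R_n(q,x)$ is regular at $x=\zeta$ for $n<2k-2$
and has a simple pole there for $n=2k-2$.
\end{theorem}

\begin{proof}
We have $R_n=\sum_{m\leq n/2}[y^n]W_m$.
The terms with $m\leq k-2$ lie in $\cA_{k-1}$ by Lemma~\ref{strip-lemma}.
For $n\leq2k-2$, the only other term has $n=2k-2$ and $m=k-1$, and
Lemma~\ref{residue-lemma} describes it.
This proves both statements with $\cA_{k-1}$ in place of $\cB_{k-1}$.

Since $\Phi_{m,L}\in1+y\Z[q,x,y]$, the series $y\partial_y\log\Phi_{m,L}$ has
coefficients in $\Z[q]$.
By Equation~(\ref{box-eqn}), $w_{m,L}$ is obtained from these logarithms by
taking second differences in $m$ and in $L$, so $y\partial_yw_{m,L}$ also
has coefficients in $\Z[q]$.
Exact division by the monic polynomial $q-1$ preserves this, so
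$nR_n\in\Z[q][[x]]$.
An element of $\cA_{k-1}$ whose Laurent coefficients lie in $\Z[q]$ belongs
to $\cB_{k-1}$, as we see by multiplying it by enough factors $x$ and
$1-x^j$ to make it a polynomial.
This gives both statements.
The last sentence of the theorem follows from Equation~(\ref{gamma-eqn}).
\end{proof}

For example, Equation~(\ref{kernel-eqn}) gives
\[
[y^4]W_2=T(x^2,1)=\left(\frac{1+x^2}{1-x^2}\right)^2
\left(\frac{x^2}{1-x^2}+\frac{(q-2)x^3}{1-x^3}-\frac{(q-1)x^4}{1-x^4}\right).
\]
The poles at the primitive cube roots of unity disappear exactly in the
Ising case $q=2$.

\section{Impossibility of a closed form in the couplings}
\label{impossibility-section}

An algebraic differential equation determines each late coefficient of a
series from the earlier ones, and this limits where new denominators can
appear.
We use the following version of Hurwitz's recurrence~\cite{hurwitz89}; the
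form with two derivations appears in~\cite{li26}.

Let $\F$ be a field of characteristic zero with a derivation $\partial$,
possibly zero, acting coefficientwise on $\F[[y]]$.
Let $\theta=y\,d/dy$.
Fix a finite set of variables $Y_{ij}$ with $i,j\geq0$.
For a polynomial $P$ in these variables over $\F[y]$, let $P[G]$ be the
result of substituting $\partial^i\theta^jG$ for $Y_{ij}$.
After multiplication by a power of $y$, any equation written with $d/dy$
can be written with $\theta$.

\begin{lemma} \label{recurrence-lemma}
Let $G=\sum_ng_ny^n\in\F[[y]]$, and let $P$ have least total degree in the
$Y_{ij}$ among nonzero polynomials with $P[G]=0$.
Then the series $S_{ij}=(\partial P/\partial Y_{ij})[G]$ are not all zero.
Let $\nu$ be their least order in $y$ and let $c_{ij}=[y^\nu]S_{ij}$.
For all $n>\nu$,
\begin{equation}
\sum_{i,j}c_{ij}\,n^j\,\partial^ig_n
=-[y^{n+\nu}]\,P\Bigl[\sum_{s<n}g_sy^s\Bigr]. \label{recurrence-eqn}
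\end{equation}
\end{lemma}

\begin{proof}
The polynomial $P$ must involve some $Y_{ij}$.
The corresponding partial derivative is nonzero and has smaller degree, so
it does not vanish at $G$.
Let $U=\sum_{s\geq n}g_sy^s$.
Taylor's formula gives
$P[G-U]=-\sum_{i,j}S_{ij}\,\partial^i\theta^jU+O(y^{2n})$.
Since $n+\nu<2n$, comparing coefficients of $y^{n+\nu}$ gives
Equation~(\ref{recurrence-eqn}).
\end{proof}

We first let both variables vary.

\begin{theorem} \label{pde-theorem}
For every complex $q\neq2$, the series $H_q(x,y)$ satisfies no algebraic
partial differential equation.
\end{theorem}

\begin{proof}
Suppose it satisfies one.
Apply Lemma~\ref{recurrence-lemma} with $\F=\C(x)$, $\partial=d/dx$, and
$g_n=R_n$, scaling $P$ so that its coefficients lie in $\C[x,y]$.
Let $D(x)$ be a common denominator of the $c_{ij}$, and let $r$ be the
largest index with $c_{rj}\neq0$ for some $j$.
The polynomial $N_n(x)=D(x)\sum_jc_{rj}(x)n^j$ has degree bounded
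independently of $n$ and is nonzero for all large $n$.

Let $k$ be a large prime, let $n=2k-2$, and let $\zeta$ be a primitive $k$th
root of unity.
Since $k$ is large, $D(\zeta)\neq0$.
By Theorem~\ref{pole-theorem}, the right side of
Equation~(\ref{recurrence-eqn}) is regular at $\zeta$, while
$\partial^iR_n$ has a pole of order exactly $i+1$.
The left side would have a pole of order $r+1$ unless $N_n(\zeta)=0$.
Thus $N_n$ has at least $k-1$ roots, which is impossible for large $k$.
\end{proof}

Theorem~\ref{pde-theorem} leaves open the possibility that the model can be
solved for special values of the horizontal coupling.
Once $x$ is a number, there are no poles left to examine.
We replace them with the primes that divide $1-x^k$.
Here it matters that $\Gamma_{k-1}$ is a product whose factors we know, so
that it cannot be divisible by these primes.

\begin{theorem} \label{fixed-theorem}
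Let $q\neq2$ and $x\neq0$ be complex numbers, with $x$ not a root of unity.
Then $\sum_nR_n(q,x)y^n$ is differentially transcendental in $y$.
\end{theorem}

\begin{proof}
Suppose not.
Then $G=\sum_ng_ny^n$ with $g_n=nR_n(q,x)$ is also differentially
algebraic.

We first reduce to the case where $q$ and $x$ are algebraic.
An equation for $G$ is a linear dependence among finitely many series
$y^s\prod_j(\theta^jG)^{e_j}$.
These have coefficients in $\Q(q,x)$, so there is a dependence with
coefficients in the subring $\Q[q,x]$ of $\C$.
Let $a$ be one of its nonzero coefficients and let
$\mathcal R=\Q[q,x,1/(ax(q-2))]$.
There is a homomorphism $\sigma:\mathcal R\to\overline\Q$ for which
$\sigma(x)$ is not a root of unity.
If $x$ is algebraic, then the Nullstellensatz provides a homomorphism, and
it sends $x$ to a Galois conjugate.
If $x$ is transcendental, then by Chevalley's theorem all but finitely many
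algebraic numbers occur as $\sigma(x)$, and we choose a large integer.
In both cases $\sigma$ extends to the elements $1/(1-x^j)$.
Applying it gives a nonzero equation for the series with parameters
$\sigma(q)\neq2$ and $\sigma(x)\neq0$.

We may therefore assume that $\F=\Q(q,x)$ is a number field.
Apply Lemma~\ref{recurrence-lemma} with $\partial=0$, using only variables
$Y_{0j}$.
We obtain a nonzero polynomial $J$ over $\F$ such that, for all large $n$,
\begin{equation}
J(n)\,g_n=-[y^{n+\nu}]\,P\Bigl[\sum_{s<n}g_sy^s\Bigr]. \label{numeric-eqn}
\end{equation}
Normalize the absolute values $|\cdot|_v$ of $\F$ so that the product
formula holds.
Choose a finite set $S$ of places, containing the archimedean ones, with
two properties.
Outside $S$, the number $q$ and the coefficients of $P$ and $J$ are
integral.
Outside $S$, the numbers $x$, $1-x$, and $q-2$ are units.

Let $k$ be a large prime, let $n=2k-2$, and let $\pi_k=1+x+\cdots+x^{k-1}$.
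We claim that the nonzero number $nJ(n)/\pi_k$ is integral at every
$v\notin S$.
This is clear if $\pi_k$ is a unit at $v$.
Otherwise $x^k=1$ and $x\neq1$ in the residue field, so $x$ has order
exactly $k$ there.
Hence $1-x,\ldots,1-x^{k-1}$ are units at $v$.
It follows that every element of $\cB_{k-1}$ takes an integral value and
that $\Gamma_{k-1}$ takes a unit value.
By Theorem~\ref{pole-theorem}, $g_s$ is integral for $s<n$, so $J(n)g_n$ is
integral by Equation~(\ref{numeric-eqn}).
The same theorem says that $g_n-n\Gamma_{k-1}/(1-x^k)$ is integral.
Thus $nJ(n)\Gamma_{k-1}/(1-x^k)$ is integral, which proves the claim.

The claim and the product formula give a constant $C$ such that
\begin{equation}
\sum_{v\in S}\log|\pi_k|_v\leq\sum_{v\in S}\log|nJ(n)|_v\leq C\log k.
\label{product-eqn}
\end{equation}
On the other hand, for each $v\in S$ we have
\begin{equation}
\log|\pi_k|_v\geq k\log\max(1,|x|_v)-o(k) \label{height-eqn}
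\end{equation}
as $k\to\infty$ through primes.
We check this in three cases.

Case 1: $|x|_v\neq1$.
Then (\ref{height-eqn}) is immediate from $\pi_k=(x^k-1)/(x-1)$.

Case 2: $|x|_v=1$ and $v$ is nonarchimedean.
If $x$ reduces to $1$, then $\pi_k$ reduces to $k$.
Otherwise $\pi_k$ reduces to zero only when $k$ is the order of $x$ in the
residue field.
Either way, $\pi_k$ is a unit for all large primes $k$.

Case 3: $|x|_v=1$ and $v$ is archimedean.
If $\xi$ is an algebraic number of modulus $1$ that is not a root of unity,
then Baker's lower bound for linear forms in
logarithms~\cite[Theorem~3.1]{baker75} gives $|\xi^k-1|\geq k^{-C(\xi)}$ for
all $k\geq2$.
We apply this to the conjugate of $x$ corresponding to $v$.

Since $x$ is neither zero nor a root of unity, Kronecker's theorem gives a
place with $|x|_v>1$, and this place lies in $S$.
By (\ref{height-eqn}), the left side of (\ref{product-eqn}) then grows at
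least linearly in $k$, a contradiction.
\end{proof}

For $q>0$ and $K_1>0$, the first argument of $H_q$ lies in $(0,1)$ in both
Equation~(\ref{high-eqn}) and Equation~(\ref{low-eqn}).
So Theorem~\ref{fixed-theorem} applies to every positive horizontal
coupling.
Taking $q=1$ in Theorems~\ref{pde-theorem} and~\ref{fixed-theorem} gives the
results for percolation.

\section{Free energy as a function of temperature}
\label{temperature-section}

We now fix the ratio $\alpha=K_2/K_1$ and vary the inverse temperature
$\beta=K_1$.
By Equation~(\ref{low-eqn}), the function to study for large $\beta$ is
$H_q(e^{-\beta},e^{-\alpha\beta})$.
When $\alpha$ is irrational, this restriction keeps different monomials in
$x$ and $y$ apart.

\begin{theorem} \label{irrational-theorem}
If $q\neq2$ and $\alpha>0$ is irrational, then
$g(\beta)=H_q(e^{-\beta},e^{-\alpha\beta})$, defined for large $\beta$, is
differentially transcendental.
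\end{theorem}

\begin{proof}
Suppose not.
Then $\C(\beta,g,g',\ldots)$ has finite transcendence degree over $\C$, so
$P(g,g',\ldots,g^{(r)})=0$ for some nonzero $P$ with constant coefficients.
Let $\Delta=-x\partial_x-\alpha y\partial_y$.
The convergent power series $P(H_q,\Delta H_q,\ldots,\Delta^rH_q)$ vanishes
at $(e^{-\beta},e^{-\alpha\beta})$ for all large $\beta$.
The numbers $i+\alpha j$ are distinct, so if this series were nonzero, its
monomial $x^iy^j$ with the smallest value of $i+\alpha j$ would dominate as
$\beta\to\infty$.
Hence the series is zero.
The operators $1,\Delta,\ldots,\Delta^r$ have different orders and so are
linearly independent over $\C(x,y)$.
We have therefore found a nonzero algebraic partial differential equation
for $H_q$, contradicting Theorem~\ref{pde-theorem}.
\end{proof}

Now let $\alpha=b/a$ for positive integers $a$ and $b$.
With $t=e^{-\beta/a}$, the function becomes $H_q(t^a,t^b)$.
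When $a=b=1$, this series also describes high temperature.
The poles are no longer visible, so we use the dependence on $q$ instead.
Treat $q$ as an indeterminate, substitute
\[
q=\epsilon^{-(a+b)},\qquad t=\epsilon u
\]
in $(q-1)H_q(t^a,t^b)$, and call the result $G$.
Let $d(h)=h+(a+b)h^2/(4ab)$.

\begin{lemma} \label{droplet-lemma}
We have $G=\sum_{h\geq1}g_h(u)\epsilon^h$, where $g_h\in\Q[u]$ has degree at
most $d(h)$.
If $2ab$ divides $h$, then $g_h$ is monic of degree $d(h)$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a polymer with $i$ horizontal edges and $j$ vertical edges,
whose bounding box has $m$ rows and $L$ columns.
Deleting the vertical edges leaves a forest with at least $m+1$ components,
so $j\geq c(\gamma)+m$.
Similarly $i\geq c(\gamma)+L$.
Also $c(\gamma)\leq mL$, with equality only when $\gamma$ is the full grid.

A monomial $q^cx^iy^j$ in the weight of $\gamma$ has $c\leq c(\gamma)$.
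It becomes $\epsilon^hu^{h+(a+b)c}$, where
\[
h=ai+bj-(a+b)c\geq aL+bm\geq2\sqrt{abmL}\geq2\sqrt{abc}.
\]
Thus $h\geq1$ and the degree in $u$ is at most $d(h)$.
Equality holds exactly when $\gamma$ is a full grid, $c=mL$, and
$aL=bm=h/2$.
If $2ab$ divides $h$, there is one such polymer up to translation, and the
monomial has coefficient $1$ because the flow polynomial is monic.
Finally, $d(h_1)+d(h_2)<d(h_1+h_2)$ for positive $h_1$ and $h_2$, so
clusters of two or more polymers contribute only terms of smaller degree.
\end{proof}

This quadratic growth is too fast for Equation~(\ref{recurrence-eqn}).

\begin{theorem} \label{rational-theorem}
Fix positive integers $a$, $b$, and $D$.
Only finitely many complex $q$ have the property that $H_q(t^a,t^b)$
satisfies an algebraic differential equation in $t$ with order and total
degree at most $D$, and all of them are algebraic.
In particular, $H_q(t^a,t^b)$ is differentially transcendental when $q$ is
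transcendental.
\end{theorem}

\begin{proof}
We first show that there is no equation over $\Q(q)$ when $q$ is an
indeterminate.
Suppose there is one.
Our substitution is injective on $\Q[q,t]$ and turns $t\,d/dt$ into
$\partial=u\,d/du$.
So it gives a nonzero equation for $G$ involving only this derivation.
Apply Lemma~\ref{recurrence-lemma} with $\F=\Q(u)$, with $\epsilon$ in place
of $y$, and using only variables $Y_{i0}$.
Scale $P$ so that its coefficients lie in $\Q[u,\epsilon]$.
Then the $c_{i0}$ lie in $\Q[u]$, and for large $h$,
\[
\sum_ic_{i0}(u)\,\partial^ig_h
=-[\epsilon^{h+\nu}]\,P\Bigl[\sum_{s<h}g_s\epsilon^s\Bigr].
\]

Let $h$ be a large multiple of $2ab$, and let $\mu$ be the largest degree of
any $c_{i0}$.
By Lemma~\ref{droplet-lemma}, the coefficient of $u^{d(h)+\mu}$ on the left
is $\sum_id(h)^i\,[u^\mu]c_{i0}$, which is nonzero for large $h$.
So the left side has degree at least $d(h)$.

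Each term on the right is a polynomial in $u$ of bounded degree times a
product of derivatives of $g_{h_1},g_{h_2},\ldots$, where
$1\leq h_s\leq h-1$ and $\sum_sh_s\leq h+\nu$.
By convexity, $\sum_sh_s^2\leq(h-1)^2+(\nu+1)^2$.
The right side therefore has degree at most $d(h-1)+O(1)$.
This is a contradiction because $d(h)-d(h-1)\to\infty$.

It follows that the monomials of degree at most $D$ in $t$, the series
$H_q(t^a,t^b)$, and its first $D$ derivatives are linearly independent over
$\Q(q)$.
Form the matrix with one column for each monomial, listing its Taylor
coefficients in $t$.
Some maximal minor of this matrix is a nonzero polynomial in $\Q[q]$.
Every value of $q$ at which the monomials are dependent is a root of this
polynomial.
\end{proof}

\section{Future work} \label{future-section}

The main question we leave open is whether the isotropic free energy is
differentially transcendental for each integer $q\geq3$.
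Theorem~\ref{rational-theorem} shows that any equations must grow in size
with $q$, so no single equation with $q$ as a polynomial parameter can
work.
It says nothing about $q=3$ alone, or about isotropic percolation.
These cases seem to need a new idea because each of our arguments uses a
second parameter.

It would also be interesting to treat other quantities and other models.
The magnetization and susceptibility have expansions of the same type, and
their first poles may again come from a single interval in each row.
For models with more couplings, such as the Ashkin--Teller and clock
models, an analog of Equation~(\ref{gamma-eqn}) would give explicit
necessary conditions for a closed form to exist.

\begin{thebibliography}{99}

\bibitem{baker75}
A.~Baker.
{\em Transcendental Number Theory}.
Cambridge University Press, 1975.

\bibitem{baxter73}
R.~J. Baxter.
Potts model at the critical temperature.
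{\em J. Phys. C}, 6:L445--L448, 1973.

\bibitem{baxter82}
R.~J. Baxter.
{\em Exactly Solved Models in Statistical Mechanics}.
Academic Press, 1982.

\bibitem{bernardi17}
O.~Bernardi and M.~Bousquet-M\'elou.
Counting coloured planar maps: differential equations.
{\em Comm. Math. Phys.}, 354:31--84, 2017.

\bibitem{deneef77}
T.~de~Neef and I.~G. Enting.
Series expansions from the finite lattice method.
{\em J. Phys. A}, 10:801--805, 1977.

\bibitem{fk72}
C.~M. Fortuin and P.~W. Kasteleyn.
On the random-cluster model I.
{\em Physica}, 57:536--564, 1972.

\bibitem{friedli17}
S.~Friedli and Y.~Velenik.
{\em Statistical Mechanics of Lattice Systems}.
Cambridge University Press, 2017.

\bibitem{guttmann00}
A.~J. Guttmann.
Indicators of solvability for lattice models.
{\em Discrete Math.}, 217:167--189, 2000.

\bibitem{guttmann96}
A.~J. Guttmann and I.~G. Enting.
Solvability of some statistical mechanical systems.
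{\em Phys. Rev. Lett.}, 76:344--347, 1996.

\bibitem{hurwitz89}
A.~Hurwitz.
Sur le d\'eveloppement des fonctions satisfaisant \`a une \'equation
diff\'erentielle alg\'ebrique.
{\em Ann. Sci. \'Ecole Norm. Sup. (3)}, 6:327--332, 1889.

\bibitem{jaekel82}
M.~T. Jaekel and J.-M. Maillard.
Inverse functional relation on the Potts model.
{\em J. Phys. A}, 15:2241--2257, 1982.

\bibitem{kolchin73}
E.~R. Kolchin.
{\em Differential Algebra and Algebraic Groups}.
Academic Press, 1973.

\bibitem{kp86}
R.~Koteck\'y and D.~Preiss.
Cluster expansion for abstract polymer models.
{\em Comm. Math. Phys.}, 103:491--498, 1986.

\bibitem{li26}
J.~Li, Y.~Li, Y.~Qi, and H.-Y. Sun.
Differential transcendence and non-holonomicity of the three-dimensional
Ising model.
arXiv:2612.02396, 2026.

\bibitem{luo26a}
R.~Luo and J.~Tian.
Droplets obstruct Onsager-type solutions of the Ising model in a magnetic
field.
arXiv:2610.20569, 2026.

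\bibitem{luo26b}
R.~Luo and J.~Tian.
Galois conjugation, droplet growth, and the differential transcendence of
the Ising model in nonzero field.
arXiv:2611.08033, 2026.

\bibitem{onsager44}
L.~Onsager.
Crystal statistics I. A two-dimensional model with an order-disorder
transition.
{\em Phys. Rev.}, 65:117--149, 1944.

\bibitem{potts52}
R.~B. Potts.
Some generalized order-disorder transformations.
{\em Proc. Cambridge Philos. Soc.}, 48:106--109, 1952.

\bibitem{rechnitzer06}
A.~Rechnitzer.
Haruspicy 2: The anisotropic generating function of self-avoiding polygons
is not D-finite.
{\em J. Combin. Theory Ser. A}, 113:520--546, 2006.

\bibitem{schinzel74}
A.~Schinzel.
Primitive divisors of the expression $A^n-B^n$ in algebraic number fields.
{\em J. Reine Angew. Math.}, 268/269:27--33, 1974.

\bibitem{temperley56}
H.~N.~V. Temperley.
Combinatorial problems suggested by the statistical mechanics of domains
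and of rubber-like molecules.
{\em Phys. Rev.}, 103:1--16, 1956.

\bibitem{tu26}
Z.~C. Tu.
Cyclotomic resonances and generic non-D-finiteness of the
three-dimensional Ising model.
arXiv:2611.37518, 2026.

\bibitem{tutte54}
W.~T. Tutte.
A contribution to the theory of chromatic polynomials.
{\em Canad. J. Math.}, 6:80--91, 1954.

\bibitem{vertigan05}
D.~Vertigan.
The computational complexity of Tutte invariants for planar graphs.
{\em SIAM J. Comput.}, 35:690--712, 2005.

\bibitem{wu82}
F.~Y. Wu.
The Potts model.
{\em Rev. Mod. Phys.}, 54:235--268, 1982.

\end{thebibliography}

\end{document}
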